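\documentclass[letterpaper,11pt]{article}
\usepackage[small]{titlesec}
\usepackage{theorem,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\theoremstyle{change}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\bs}{\backslash}
\newcommand{\OF}{{\mathfrak o}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\kf}{{\mathbf k}}
\newcommand{\Gsc}{G_{\rm sc}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ep}{{\rm ep}}
\newenvironment{proof}{\vspace{1ex}\noindent\emph{Proof.}\hspace{0.5em}}{\hfill\rule{1ex}{1ex}\vspace{2ex}}
\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
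\newtheorem{proposition}[lemma]{Proposition.}

\begin{document}

\begin{center}
{\bf\Large Automorphic representations with prescribed\\[0.5ex] weight and ramification}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a reductive group over a totally real field, with absolutely simple adjoint group and with discrete series at infinity. We obtain an asymptotic formula, with a power saving, for the multiplicity of an irreducible representation of a maximal compact subgroup of $G(\A_f)$ in the Euler characteristic of $L^2$-cohomology. The formula is uniform in the weight, the depth and the set of ramified primes.

We deduce that, up to twisting and with finitely many exceptions, every compatible choice of a weight and of local inertial classes admitting types is realized by a discrete automorphic representation with no further ramification. This extends a theorem of Weinstein for $\GL_2$ to groups of every Dynkin type. We also give an application to congruences between algebraic automorphic forms.
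\end{abstract}

\section{Introduction}

\subsection{Motivation}
The possible ramification of a Hecke character is easy to describe. Characters of the local unit groups, almost all trivial, and a character at infinity come from a Hecke character if and only if their product is trivial on the global units. The corresponding problem for a reductive group $G$ is to decide whether there is an automorphic representation of a given weight whose component at \emph{every} finite place lies in a given inertial class, i.e., Bernstein component.

The usual constructions give up control somewhere. They allow unknown ramification at an auxiliary place \cite{Clo86}, or they take the weight to be large in terms of the prescribed classes \cite{Che07,CC09,ST16}. Some exceptions are unavoidable, as there is no elliptic cusp form of level 1 and weight 4. Weinstein \cite{Wei09} proved that for $\GL_2$ over a totally real field there are, up to twisting, only finitely many exceptions.

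In higher rank, results of this kind have been available for special families. Conley \cite{Con11} extended Weinstein's method to certain definite unitary groups. Gross \cite{Gro11} found exact multiplicity formulas for Steinberg and simple supercuspidal local components. For general $G$, the closest result is due to Kim, Shin and Templier \cite{KST20}. They obtained a multiplicity formula with a power saving for Yu's supercuspidal representations at a fixed finite set of places of large residue characteristic, with a regularity condition on the weight. They also treated Steinberg representations at a varying set of places.

In this paper we prove the analogue of Weinstein's theorem for general $G$. The inertial classes need not be supercuspidal, small primes are allowed, and the weight, the depths and the ramified primes may all vary at once.

Throughout, $F$ is a totally real field with adele ring $\A$, and $G$ is a connected reductive $F$-group whose adjoint group is absolutely simple. Let $A_G$ be the maximal $\Q$-split central torus of ${\rm Res}_{F/\Q}G$. We assume that
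\begin{equation}\label{e:ds}
 G(F\otimes\R)/A_G(\R)\ \text{ has a compact Cartan subgroup.}
\end{equation}
Examples include symplectic, odd orthogonal and CM unitary groups over any $F$, all groups of type $G_2$, $F_4$, $E_7$ or $E_8$, and ${\rm GSp}_{2n}$ over $\Q$. For $F\neq\Q$, condition \eqref{e:ds} allows ${\rm SL}_2$ and ${\rm PGL}_2$, but excludes $\GL_2$ because of its center.

\subsection{Types and local results}\label{s:types}
An inertial class $\s_v$ of $G(F_v)$ \emph{has a type} \cite{BK98} if there is an irreducible representation $\rho$ of a compact open subgroup such that the irreducible representations containing $\rho$ are exactly those in $\s_v$. By work of Kim and Yu \cite{KY17} and Fintzen \cite{Fin21}, every class has a type if $G$ splits over a tame extension of $F_v$ and the residue characteristic does not divide the order of the Weyl group. This covers all but finitely many $v$. The recent preprint \cite{Types1} constructs types for all inertial classes of all reductive $p$-adic groups; see also \cite{Types2}.

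We use nothing about the way types are constructed. Inducing a type, we obtain an irreducible representation $\sigma_v$ of a maximal compact subgroup $K_v$, and our test function is the character of $\sigma_v$. The main local result (Proposition~\ref{p:local}) bounds the orbital integrals of this function and of its constant terms, uniformly in $v$, $K_v$ and $\sigma_v$. If $K_v$ is hyperspecial or $\sigma_v$ has large level, the saving comes from the character values. In the remaining case it comes from the volume of the orbit. Related estimates for characteristic functions of congruence subgroups were proved by Finis and Lapid \cite{FL18}, and like them we reduce to counting solutions of polynomial congruences.

\subsection{An asymptotic multiplicity formula}
A \emph{weight} is an irreducible algebraic representation $\xi$ of $({\rm Res}_{F/\Q}G)_\C$. We consider representations $\pi$ in the discrete spectrum on which $A_G(\R)^0$ acts by the inverse of the central character of $\xi$, and we write $m(\pi)$ for the multiplicity. We say that $\pi$ has weight $\xi$ if $\pi_\infty\otimes\xi$ has non-zero relative Lie algebra cohomology. Let $\ep(\pi_\infty\otimes\xi)$ be the Euler characteristic of this cohomology, normalized as in \cite{Art89}.

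Let $K=\prod K_v$ be a maximal compact open subgroup of $G(\A_f)$, and let $\sigma$ be an irreducible representation of $K$. Assume that $\xi$ and $\sigma$ have compatible central characters, and that $K$ satisfies the normalization \eqref{e:norm} below. Theorem~\ref{t:asymp} states that
\[
 \sum_\pi m(\pi)\,\ep(\pi_\infty\otimes\xi)\dim\Hom_K(\sigma,\pi_f)=c_GD+O(D^{1-\delta}),\qquad D=\frac{\dim\xi\,\dim\sigma}{\vol(K)},
\]
where $c_G\neq0$, $\delta>0$ and the implied constant are independent of $\xi$, $K$ and $\sigma$.

\subsection{Prescribed inertial classes}\label{s:introexist}
Fix a reductive model of $G$ outside a finite set $S_0$ of finite places, with groups of integral points $K_v^0$. Let $Z$ be the center of $G$ and let $Z_v^0$ be the maximal compact subgroup of $Z(F_v)$. The group $\mu=Z(F)\cap\prod_vZ_v^0$ is finite.

Let $\s=(\s_v)_{v<\infty}$ be a family of inertial classes, almost all of which are \emph{principal}, meaning that they contain the trivial representation. Each $\s_v$ determines a character $\omega_{\s_v}$ of $Z_v^0$. We call $(\xi,\s)$ \emph{compatible} if the central character of $\xi$ agrees with $\prod_v\omega_{\s_v}$ on $\mu$. This is necessary for $(\xi,\s)$ to come from an automorphic representation. A \emph{twist} of $(\xi,\s)$ is obtained by tensoring $\xi$ with an algebraic character, and each $\s_v$ with a character of $G(F_v)/G_v^+$. Here $G_v^+$ is the image of $\Gsc(F_v)$, and $\Gsc$ is the simply connected cover of the derived group.

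\begin{theorem}[Theorem \ref{t:exist}]\label{t:intro}
Consider the compatible pairs $(\xi,\s)$ such that every $\s_v$ has a type. For all such pairs outside finitely many twist classes, there is a discrete automorphic representation $\pi$ of weight $\xi$ such that $\pi_v\in\s_v$ for all finite $v$, and such that $\pi_v$ is $K_v^0$-spherical whenever $v\notin S_0$ and $\s_v$ is principal.
\end{theorem}

If $G$ is simply connected, there are no non-trivial twists and the set of exceptions is finite. By \cite{Types1}, the condition on types is always satisfied; our proofs do not depend on that preprint. The representation $\pi$ is cuspidal if $\xi$ has regular highest weight, or if some $\s_v$ is supercuspidal, or if $G$ is anisotropic modulo its center. In the other cases we do not prove cuspidality.

\subsection{Congruences}
Suppose that $G(F\otimes\R)$ is compact. Fintzen and Shin \cite{FS21} constructed special supercuspidal types at $p$ and used them to show that automorphic forms are congruent, modulo any power of $p$, to forms that are supercuspidal at $p$. We show in Theorem~\ref{t:cong} that modulo $p$ almost any inertial class will do, provided that it has the right central character. The proof shows that every admissible Serre weight occurs in the reduction of every sufficiently ramified $\sigma_v$. For $\GL_2$, asymptotic results on such multiplicities are due to Rozensztajn \cite{Roz14}.

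\subsection{Structure of the paper}
Sect.~\ref{s:char} contains the bounds for characters of maximal compact subgroups. In Sect.~\ref{s:int} we estimate the local integrals that occur in Arthur's $L^2$-Lefschetz formula. The global theorems are proved in Sect.~\ref{s:global}.

\section{Characters of maximal compact subgroups}\label{s:char}
In this section we prove two bounds for character values. The first holds at all places and is strong when the level is large. The second concerns hyperspecial subgroups and is strong when the residue field is large.

\subsection{Basic local notations}
Write $\g=\mathfrak z\oplus\g'$ for the Lie algebra of $G$, with $\g'$ simple. Fix a faithful representation of $G$, an $\OF_F$-lattice $\Lambda\subset\g'$, a non-degenerate invariant symmetric form $B$ on $\g$, a minimal Levi subgroup $M_0$, and a non-trivial character $\psi$ of $\A/F$. For $v\in S_0$ choose a special maximal compact subgroup $K_v^0$. After conjugating finitely many of the $K_v^0$, we may assume that all are in good position relative to $M_0$. The letters $C,\delta$ denote positive constants that may change from line to line. They, and all implied constants, depend only on these choices unless we say otherwise.

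Let $e$ be the positive integer of Lemma~\ref{l:torsion}, which depends only on $G$. Let $v$ be a finite place, with ring of integers $\OF$, uniformizer $\varpi$, and residue field $\kf$ of order $q$ and characteristic $p$. The lattice $\Lambda_v$ defines a norm and an operator norm $\|\cdot\|$ on $\g'(F_v)$. Put $\Delta(g)=\|\Ad(g)-1\|$; this vanishes only for central $g$.

We fix a finite set $S\supset S_0$ of finite places, and call the other finite places \emph{good}. We take $S$ so large that the following holds for good $v$. The prime $p$ is unramified in $F$ and large in terms of $G$ and $e$, the character $\psi_v$ is unramified, $B$ is perfect on the Lie algebra of the model, $\Lambda_v$ is the Lie algebra of its derived group, and $\Lambda_v\otimes\bar\kf$ is simple. We will enlarge $S$ finitely many times.

Let $\mathcal K_v\ni K_v^0$ be a finite set of representatives for the conjugacy classes of maximal compact subgroups of $G(F_v)$. For good $v$ we take each $K\in\mathcal K_v$ to be the stabilizer $K_x$ of a point $x$ of the extended building lying over the barycenter of a face of a fixed alcove \cite{Tit79}. The alcove is chosen in an apartment of $M_0$, with the vertex of $K_v^0$ in its closure. Thus $K$ contains the first congruence subgroup of $K_v^0$. We write $\g_{x,r}$ and $G_{x,r}$ for the Moy--Prasad filtrations \cite{MP94}. Since $p$ is large, $\exp$ maps $\g_{x,0+}$ bijectively onto $G_{x,0+}$ and preserves corresponding Haar measures.

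For good $v$ put $\kk=\g'_{x,0}$, so that $\varpi\Lambda_v\subset\kk\subset\varpi^{-1}\Lambda_v$. For $v\in S$ let $\kk$ be a sufficiently small $K$-stable lattice in $\g'(F_v)$. In both cases the groups $K(n)=\exp(\varpi^n\kk)$, $n\geq1$, are normal in $K$ and open in $K\cap G_v^+$, and there are $K$-equivariant isomorphisms
\begin{equation}\label{e:abelian}
 K(a)/K(n)\simeq\varpi^a\kk/\varpi^n\kk,\qquad 1\leq a\leq n\leq 2a.
\end{equation}

A \emph{local datum} is a pair $(K,\sigma)$, where $K\in\mathcal K_v$ and $\sigma$ is an irreducible smooth representation of $K$, subject to the following normalization:
\begin{equation}\label{e:norm}
 \text{if $v\notin S_0$, $K$ is hyperspecial and $\sigma|_{K\cap G_v^+}$ is trivial, then $K=K_v^0$.}
\end{equation}
Its \emph{level} is $0$ if $v$ is good, $K=K_v^0$ and $\sigma$ is trivial on $K\cap G_v^+$. Otherwise the level is the least $n\geq1$ such that $\sigma$ is trivial on $K(n)$. We put
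\[
 \phi_\sigma(g)=\frac{|\tr\,\sigma(g)|}{\dim\sigma}\quad(g\in K),\qquad\phi_\sigma(g)=0\quad(g\notin K).
\]

\subsection{Small values of polynomials}
For a polynomial $P$ over $F_v$, let $\|P\|$ be the largest absolute value of a coefficient.

\begin{lemma}\label{l:poly}
Let $P\neq0$ have degree at most $d$ in $r$ variables, and let $\eta>0$. Then the set of $t\in\OF^r$ with $|P(t)|\leq\eta\|P\|$ has volume at most $C\eta^\delta$. Here $\vol(\OF)=1$, and $C,\delta$ depend only on $d$ and $r$.
\end{lemma}
\begin{proof}
We may assume $\eta<1$. If $r=1$, then $|P(t)|/\|P\|=\prod|t-a_i|$, where the $a_i$ are the roots of absolute value at most 1. One factor must be at most $\eta^{1/d}$, so the volume is at most $d\eta^{1/d}$. If $r>1$, expand $P$ in powers of $t_r$ and choose a coefficient $P_j$ with $\|P_j\|=\|P\|$. The set where $|P_j|\leq\eta^{1/2}\|P\|$ is bounded by induction. Outside this set, apply the case $r=1$ to the variable $t_r$, with $\eta^{1/2}$ in place of $\eta$.
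\end{proof}

\begin{lemma}\label{l:random}
Let $K\in\mathcal K_v$, let $T$ be a non-zero endomorphism of $\g'(F_v)$, and let $0\neq X\in\g'(F_v)$. For $\eta>0$, the proportion of $h\in K$ such that
\[
 \|T\,\Ad(h)X\|\leq\eta\,\|T\|\,\|X\|
\]
is $\ll(q^C\eta)^\delta$. If $v$ is good and $K=K_v^0$, it is $\ll\eta^\delta$.
\end{lemma}
\begin{proof}
Since $G$ is unirational over $F$, there is a dominant rational map $\theta$ from an affine $r$-space to $G$ with $\theta(0)=1$. Let $Q$ be a common denominator for the entries of $\theta^{\pm1}$ and $\Ad\,\theta$, with $Q(0)=1$, and write $\Ad\,\theta(t)=R(t)/Q(t)$ on $\g'$. The representation $\g'$ is absolutely irreducible, so by Burnside's theorem the coefficients of $R$ span ${\rm End}(\g')$. Their $\OF$-span therefore contains $\varpi^{c_v}{\rm End}(\Lambda_v)$, where $c_v=0$ for good $v$. It follows that, for every endomorphism $T'$, some coordinate of $T'R(t)X$ is a polynomial of norm at least $q^{-c_v}\|T'\|\|X\|$.

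Choose $b_v\geq1$, with $b_v=1$ for good $v$, such that $|Q(\varpi^{b_v}t)|=1$ and $\theta(\varpi^{b_v}t)\in K$ for all $t\in\OF^r$ and all $K\in\mathcal K_v$. If $h\in K$ and $t\in\OF^r$ are independent and uniformly distributed, then $h\theta(\varpi^{b_v}t)$ is uniformly distributed in $K$. Fix $h$ and put $T'=T\Ad(h)$, so that $\|T'\|\geq q^{-C}\|T\|$. Some coordinate of $T'R(\varpi^{b_v}t)X$ has norm at least $q^{-C}\|T\|\|X\|$. Lemma~\ref{l:poly} now gives the first assertion.

For the second, use $h\theta(t)$ with $t$ restricted to the set where $|Q(t)|=1$. On this set $\theta(t)\in K_v^0$, and by Lemma~\ref{l:poly} it has volume at least $1/2$ once $q$ is large. Since $\|T'\|=\|T\|$, no power of $q$ is lost.
\end{proof}

\subsection{Bounds for character values}

\begin{proposition}\label{p:deep}
Let $(K,\sigma)$ be a local datum of level $n\geq1$ at any finite place. For non-central $g\in K$ we have
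\[
 \phi_\sigma(g)\ll\big(q^{C-n/2}\Delta(g)^{-1}\big)^\delta.
\]
\end{proposition}
\begin{proof}
Since $\phi_\sigma\leq1$ and $\Delta(g)\leq q^C$, we may assume $n\geq2$. Put $a=\lceil n/2\rceil$, and let $\kk^*\subset\g'(F_v)$ be the dual lattice of $\kk$ under $B$. Using \eqref{e:abelian}, we identify the character group of $K(a)/K(n)$ with $\kk^*/\varpi^{n-a}\kk^*$. By Clifford's theorem, the characters occurring in $\sigma$ form a single $K$-orbit and have equal multiplicities. Let $X\in\kk^*$ represent one of them. As $\sigma$ is non-trivial on $K(n-1)$, we have $X\notin\varpi\kk^*$.

The operator $\sigma(g)$ permutes the isotypic subspaces, and only the subspaces it preserves contribute to its trace. Hence $\phi_\sigma(g)$ is at most the proportion of $h\in K$ with
\begin{equation}\label{e:fixed}
 (\Ad(g)-1)\Ad(h)X\in\varpi^{n-a}\kk^*.
\end{equation}
The norms defined by $\kk^*$ and $\Lambda_v$ differ by a factor of at most $q^C$. So the result follows from Lemma~\ref{l:random} with $T=\Ad(g)-1$.
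\end{proof}

For level 1 we need the following theorem of Gluck \cite{Glu93}. If $H$ is a simply connected, absolutely almost simple group over $\kf$, then every non-linear irreducible character $\Theta$ of $H(\kf)$ satisfies $|\Theta(h)|\ll q^{-1/2}\Theta(1)$ for non-central $h$.

\begin{proposition}\label{p:hyper}
Let $v$ be good, and let $(K,\sigma)$ be a local datum of level $n\geq1$ with $K$ hyperspecial. If $g\in K$ acts non-trivially on $\kk/\varpi\kk$, then $\phi_\sigma(g)\ll q^{-\delta}$.
\end{proposition}
\begin{proof}
By \eqref{e:norm}, $\sigma$ is non-trivial on $K\cap G_v^+$. After conjugating by an element of the adjoint group, we may assume that $K=K_v^0$. Then $\kk=\kk^*=\Lambda_v$ and $\Delta(g)=1$. If $n\geq2$, the bound follows from \eqref{e:fixed} and the second part of Lemma~\ref{l:random}.

Let $n=1$. Schur's lemma gives
\[
 \phi_\sigma(g)^2=\frac1{\dim\sigma}\int_K\tr\,\sigma(ghg^{-1}h^{-1})\,dh,\qquad\vol(K)=1.
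\]
The commutators lie in the image of $\Gsc(\OF)$, which is the normal subgroup $K\cap G_v^+$. The pullback of $\sigma$ to $\Gsc(\OF)$ is a sum of non-trivial irreducible representations of the perfect group $\Gsc(\kf)$. By Gluck's theorem, the integrand is $\ll q^{-1/2}\dim\sigma$ unless $\Ad(g)$ and $\Ad(h)$ commute modulo $\varpi$.

The reduction of $\Ad(g)$ has a non-zero fixed vector, because centralizers in a semisimple group have positive dimension. Lift it to $X\in\Lambda_v$. Each exceptional $h$ satisfies $(\Ad(g)-1)\Ad(h)X\in\varpi\Lambda_v$. By Lemma~\ref{l:random}, these $h$ have measure $\ll q^{-\delta}$.
\end{proof}

\section{Local integrals}\label{s:int}
We now bound the local factors of the non-central terms in the trace formula.

\subsection{Definition of the local integral}
Let $M\supset M_0$ be a Levi subgroup over $F$, and let $P=MU$ be a parabolic subgroup with unipotent radical $U$. We normalize the Haar measures on $G(F_v)$, $M(F_v)$ and $U(F_v)$ so that their intersections with $K_v^0$ have volume 1.

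Let $\gamma\in M(F_v)$ satisfy $\gamma^e=1$. Let $M_\gamma$ be the identity component of its centralizer in $M$, with Lie algebra $\mathfrak m_\gamma$. We call $(M,\gamma)$ \emph{non-central} if $M_\gamma\neq G$. On $M_\gamma(F_v)$ we take the Haar measure induced by the self-dual measure for $\psi_v\circ B$ on $\mathfrak m_\gamma$, multiplied by the Artin factor $L_v(1,X^*(M_\gamma))$. This factor lies between two positive constants. Define
\begin{equation}\label{e:J}
 J_M(\gamma,\phi)=\int_{K_v^0}\int_{U(F_v)}\int_{M_\gamma(F_v)\bs M(F_v)}\phi(k^{-1}m^{-1}\gamma muk)\,dm\,du\,dk.
\end{equation}

\subsection{Volumes of orbits at good places}
In this subsection $v$ is good and $K=K_x\in\mathcal K_v$. For a point $y$ of the building and a subspace $\mathfrak h\subset\g(F_v)$, put
\[
 f_y(\mathfrak h)=\dim_\kf\big((\mathfrak h\cap\g_{y,0+})/(\mathfrak h\cap\varpi\g_{y,0})\big).
\]

\begin{lemma}\label{l:volume}
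There is a set of $O(1)$ pairs $(w,\gamma')$ with the following properties. The point $y=wx$ lies in the fixed apartment, the element $\gamma'\in M(F_v)\cap K_y$ is $M(F_v)$-conjugate to $\gamma$, and every non-negative locally constant class function $\phi$ on $K$, extended by zero, satisfies
\[
 J_M(\gamma,\phi)\ll\sum_{(w,\gamma')}q^{-(f_y(\g)-f_y(\mathfrak m_{\gamma'}))/2}\ \mathbb E_u\,\phi(w^{-1}\gamma'uw).
\]
Here $\mathbb E_u$ is the average over $u\in U(F_v)\cap K_y$.
\end{lemma}
\begin{proof}
In this proof we write $G,P,M,U$ for the groups of $F_v$-points. Since $K$ contains an Iwahori subgroup, $P\bs G/K$ has $O(1)$ elements, with representatives $w$ that preserve the apartment. For $y=wx$ we have $P\cap K_y=(M\cap K_y)(U\cap K_y)$.

Let $\mathcal F(k)$ be the inner double integral in \eqref{e:J}, viewed as a function on $G$. It is right $K$-invariant and transforms under $P$ by the modulus character. Therefore
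\[
 J_M(\gamma,\phi)=\sum_w\frac{\vol(K)}{\vol(P\cap K_y)}\,\mathcal F(w).
\]
Breaking up $M_\gamma\bs M$ into $(M\cap K_y)$-orbits, we obtain
\begin{equation}\label{e:orbits}
 J_M(\gamma,\phi)=\sum_w\sum_m\frac{\vol(K)}{\vol(M_{\gamma'}\cap K_y)}\,\mathbb E_u\,\phi(w^{-1}\gamma'uw),
\end{equation}
where $m$ runs over the double cosets in $M_\gamma\bs M/(M\cap K_y)$ such that $\gamma'=m^{-1}\gamma m$ lies in $K_y$.

We claim that the inner sum has $O(1)$ terms. Since $M_\gamma$ has bounded index in the full centralizer, it suffices to count the conjugacy classes of elements of order dividing $e$ in $M\cap K_y$. This group is an extension of $\mathsf M(\kf)$ by the pro-$p$ group $M\cap G_{y,0+}$, where $\mathsf M$ has reductive identity component $\mathsf M^0$ of bounded rank and has $O(1)$ components. By the Schur--Zassenhaus theorem we may count in $\mathsf M(\kf)$.

An element $s$ of order dividing $e$ normalizes a Borel subgroup of $\mathsf M^0$ and a maximal torus $\mathsf T$ in it \cite[Thm.~7.5]{Ste68}. Hence every such element of $s\mathsf M^0$ is conjugate over $\bar\kf$ to $st$ with $t\in(\mathsf T^s)^0$ and $t^e=1$. So there are $O(1)$ geometric classes. Each component of the centralizer of $s$ in $\mathsf M^0$ meets $\mathsf T^s$, so this centralizer has $O(1)$ components. The claim follows from Lang's theorem.

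It remains to estimate the volumes in \eqref{e:orbits}. The dual lattice of $\g_{y,0}$ under $B$ is $\varpi^{-1}\g_{y,0+}$, as one sees on root spaces over an unramified splitting field. The orthogonal projection onto $\mathfrak m_{\gamma'}$ preserves the filtration at $y$, because $y$ lies in an apartment of $M$ and $p\nmid e$. Thus, for $\mathfrak h=\g$ and for $\mathfrak h=\mathfrak m_{\gamma'}$, the lattice $\mathfrak h\cap\g_{y,0}$ has self-dual volume $q^{-f_y(\mathfrak h)/2}$.

We have $[K_y:G_{y,0+}]\ll[\g_{y,0}:\g_{y,0+}]$, and so $\vol(K)\ll q^{-f_y(\g)/2}$. On the other hand, $M_{\gamma'}\cap K_y$ contains $\exp(\mathfrak m_{\gamma'}\cap\g_{y,0+})$. As $p\nmid e$, the centralizer of $\gamma'$ in $M\cap K_y$ surjects onto its centralizer in $\mathsf M(\kf)$. The latter has $\gg q^d$ elements, where $d$ is the dimension of $(\mathfrak m_{\gamma'}\cap\g_{y,0})/(\mathfrak m_{\gamma'}\cap\g_{y,0+})$. It follows that $\vol(M_{\gamma'}\cap K_y)\gg q^{-f_y(\mathfrak m_{\gamma'})/2}$.
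\end{proof}

\begin{lemma}\label{l:gap}
If $x$ is not hyperspecial and $(M,\gamma)$ is non-central, then $f_y(\g)>f_y(\mathfrak m_{\gamma'})$ for every pair in Lemma~\ref{l:volume}.
\end{lemma}
\begin{proof}
Put $\bar\g_r=\g'_{y,r}/\g'_{y,r+}$, and identify $\bar\g_r$ with $\bar\g_{r+1}$ by means of $\varpi$. This gives a graded Lie algebra $\bar\g=\bigoplus_{r\in\R/\Z}\bar\g_r$. A Chevalley basis shows that $\bar\g\otimes\bar\kf\simeq\Lambda_v\otimes\bar\kf$, so $\bar\g$ is simple. Since $y$ is not hyperspecial, some $\bar\g_r$ with $r\neq0$ is non-zero. The subalgebra generated by the $\bar\g_r$ with $r\neq0$ is normalized by $\bar\g_0$. It is therefore a non-zero ideal, and equals $\bar\g$.

If $f_y(\g)=f_y(\mathfrak m_{\gamma'})$, then the graded subalgebra attached to $\mathfrak m_{\gamma'}\cap\g'$ contains all $\bar\g_r$ with $r\neq0$, and so equals $\bar\g$. Comparing dimensions gives $\g'\subset\mathfrak m_{\gamma'}$. Hence $M_{\gamma'}=G$, a contradiction.
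\end{proof}

\subsection{The local integral for a ramified datum}

\begin{proposition}\label{p:local}
Let $v$ be any finite place, let $(K,\sigma)$ be a local datum of level $n\geq1$, and let $(M,\gamma)$ be non-central with $\gamma^e=1$. Then
\[
 J_M(\gamma,\phi_\sigma)\ll q^{-\delta n}.
\]
\end{proposition}
\begin{proof}
We have $J_M(\gamma,1_K)\ll1$. For good $v$ this follows from Lemma~\ref{l:volume}. For $v\in S$ it holds because there are only finitely many choices of $K$, $M$ and the conjugacy class of $\gamma$. We first show that
\begin{equation}\label{e:A}
 J_M(\gamma,\phi_\sigma)\ll q^{C-\delta n}.
\end{equation}
Suppose that $\gamma\notin Z$. Each element $g=k^{-1}m^{-1}\gamma muk$ has the same eigenvalues on $\g'$ as $\gamma$. One of them is an $e$-th root of unity $\zeta\neq1$, so $\Delta(g)\geq|\zeta-1|_v\gg1$. Proposition~\ref{p:deep} gives \eqref{e:A}.

Suppose that $\gamma\in Z$. Then $U\neq1$ and $g=\gamma k^{-1}uk$. If $g\in K$, then $\|\Ad(u)\|\leq q^C$. Since ${\rm ad}(\log u)$ is a fixed polynomial in $\Ad(u)-1$ without constant term, we get $\|\log u\|\leq q^C\Delta(g)$. So the part of the integral where $\Delta(g)\leq q^{-n/4}$ is $\ll q^{C-n/4}$. On the remaining part we apply Proposition~\ref{p:deep}. This proves \eqref{e:A}.

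The bound \eqref{e:A} suffices if $v\in S$, or if $n$ exceeds a suitable constant. It remains to prove that $J_M(\gamma,\phi_\sigma)\ll q^{-\delta}$ for good $v$. If $x$ is not hyperspecial, this follows from Lemmas~\ref{l:volume} and~\ref{l:gap}, because $\phi_\sigma\leq1$. Let $x$ be hyperspecial, and consider a pair $(w,\gamma')$ from Lemma~\ref{l:volume}. If $\gamma'\notin Z$, then $\gamma'u$ acts non-trivially on $\g'_{y,0}/\varpi\g'_{y,0}$ for all $u$, since it has an eigenvalue $\zeta$ as above and $p\nmid e$. If $\gamma'\in Z$, the same holds outside a set of $u$ of proportion at most $q^{-1}$. In both cases Proposition~\ref{p:hyper} shows that the average $\mathbb E_u$ is $\ll q^{-\delta}$.
\end{proof}

\subsection{The archimedean factor}
Here all groups are viewed over $\Q$ by restriction of scalars. Let $\lambda$ be the highest weight of $\xi$, let $\varrho$ be half the sum of the positive roots, and put $|\xi|=\max_\alpha|\langle\lambda+\varrho,\alpha^\vee\rangle|$.

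We use the function $\Phi_M(\gamma,\xi)$ of \cite[Sect.~4]{Art89}. It vanishes unless $\gamma$ lies in a maximal real torus $T$ of $M$ that is compact modulo the $\Q$-split center $A_M$. For such $\gamma$ we have $\Phi_G(\gamma,\xi)=\tr\,\xi(\gamma)$. In general, if $\gamma$ has finite order, then $\Phi_M(\gamma,\xi)$ is a linear combination, with coefficients bounded independently of $\xi$, of the traces of $\gamma$ on the irreducible representations of $M$ whose highest weights have the form $w(\lambda+\varrho)-\varrho$, with $w$ in the Weyl group $W$. See \cite[Sects.~4, 5]{GKM97} or the proof of \cite[Lemma~6.11]{ST16}.

\begin{proposition}\label{p:arch}
If $\gamma\in M(F)$, $\gamma^e=1$ and $(M,\gamma)$ is non-central, then $|\Phi_M(\gamma,\xi)|\ll|\xi|^{-1}\dim\xi$.
\end{proposition}
\begin{proof}
Let $R\supset R_\gamma$ be the root systems of $T$ in $G$ and $M_\gamma$. The Weyl character formula at a singular element \cite[Prop.~1.9]{CC09} gives
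\[
 |\Phi_M(\gamma,\xi)|\ll\sum_{w\in W}\ \prod_{\alpha\in R_\gamma^+}|\langle w(\lambda+\varrho),\alpha^\vee\rangle|.
\]
The same product over all of $R^+$ is a constant multiple of $\dim\xi$, and the omitted factors are positive integers. Since $M_\gamma$ is defined over $F$, the set $R\setminus R_\gamma$ meets every irreducible factor of $R$. Its span is stable under the reflections in $R_\gamma$ and under those in $R\setminus R_\gamma$, so it equals the span of $R$. Hence, for each $w$, some omitted factor is $\gg|\xi|$.
\end{proof}

\section{The multiplicity formula and applications}\label{s:global}
In this section we insert the local bounds into the trace formula and prove the global theorems.

\subsection{Basic global notations}
A \emph{global datum} $(\xi,K,\sigma)$ consists of a weight $\xi$ and local data $(K_v,\sigma_v)$, equal to $(K_v^0,\mathbf 1)$ for almost all $v$. We put $K=\prod K_v$ and $\sigma=\otimes\sigma_v$. Note that $Z(F)\cap K=\mu$. We call the datum \emph{compatible} if $\mu$ acts on $\xi$ and $\sigma$ by the same character. Let $n_v$ be the level of $(K_v,\sigma_v)$, and let $\Sigma\supset S$ be the set of places with $n_v\geq1$. Put
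\[
 N=|\xi|\prod_vq_v^{n_v},\qquad D=\frac{\dim\xi\,\dim\sigma}{\vol(K)}.
\]
For $v\in\Sigma$ we have $\vol(K_v)\geq q_v^{-C}$ and $\dim\sigma_v\leq[K_v:Z_v^0K_v(n_v)]\leq q_v^{Cn_v}$. Hence
\begin{equation}\label{e:DN}
 D\ll N^C.
\end{equation}

Let $h$ be the function equal to $\vol(K)^{-1}\overline{\tr\,\sigma}$ on $K$ and to zero elsewhere. Then $\tr\,\pi_f(h)=\dim\Hom_K(\sigma,\pi_f)$. Put
\[
 \mathcal L(\xi,K,\sigma)=\sum_\pi m(\pi)\,\ep(\pi_\infty\otimes\xi)\dim\Hom_K(\sigma,\pi_f).
\]
Under the assumption \eqref{e:ds}, Arthur's formula \cite[Thm.~6.1]{Art89} states that
\begin{equation}\label{e:arthur}
 \mathcal L(\xi,K,\sigma)=\sum_{M\supset M_0}a_M\sum_\gamma\frac{\chi(M_\gamma)}{\iota^M(\gamma)}\,\Phi_M(\gamma,\xi)\,h_M(\gamma).
\end{equation}
Here $\gamma$ runs over the semisimple conjugacy classes of $M(F)$. The $a_M$ are constants with $a_G=1$, and $\iota^M(\gamma)$ is a positive integer, equal to 1 for central $\gamma$. The factor $h_M(\gamma)$ is the finite-adelic integral of $h$ given by the formula \eqref{e:J}, multiplied by a modulus factor that is 1 when $\gamma$ has finite order. Up to a bounded non-zero factor, $\chi(M_\gamma)$ is the volume of $M_\gamma(F)A_M(\R)^0\bs M_\gamma(\A)$ divided by the volume of the compact inner form of $M_\gamma(F\otimes\R)/A_M(\R)^0$. The product $\chi(M_\gamma)h_M(\gamma)$ does not depend on the measure on $M_\gamma$. We write $\chi(G)\neq0$ for the value attached to the measure with $\vol(\prod K_v^0)=1$.

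We say that $(M,\gamma)$ \emph{contributes} if $\Phi_M(\gamma,\xi)h_M(\gamma)\neq0$.

\subsection{The contributing conjugacy classes}

\begin{lemma}\label{l:torsion}
There is an integer $e\geq1$, depending only on $G$, such that $\gamma^e=1$ whenever $(M,\gamma)$ contributes or $\gamma\in\mu$.
\end{lemma}
\begin{proof}
Consider the eigenvalues of $\gamma$ in a fixed faithful $\Q$-representation of ${\rm Res}_{F/\Q}G$. They are units at all finite places, since $h$ is supported on a compact group. For the same reason, every $\Q$-rational character of ${\rm Res}_{F/\Q}M$ takes the value $\pm1$ on $\gamma$. As $\gamma$ lies in a real torus that is compact modulo $A_M$, it lies in a compact subgroup at infinity. By Kronecker's theorem its eigenvalues are roots of unity of bounded degree.
\end{proof}

The following lemma combines standard arguments; compare \cite[Sect.~7]{Kot86} and \cite[Sect.~8]{ST16}.

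\begin{lemma}\label{l:count}
The number of contributing pairs $(M,\gamma)$ is $\ll C^{|\Sigma|}$. For each of them, and for each $v\notin\Sigma$, the group $M_\gamma$ is unramified at $v$ and $J_M(\gamma,\phi_{\sigma_v})=1+O(q_v^{-2})$.
\end{lemma}
\begin{proof}
The elements of $M(F)$ of order dividing $e$ lie in finitely many geometric conjugacy classes. Fix a representative $\gamma_0\in M(F)$ of one of them. Let $H$ be its full centralizer in $M$; the finite group $\Pi=H/H^0$ is abelian. We enlarge $S$ so that, outside $S$, the element $\gamma_0$ is integral, $H$ is smooth, $H^0$ is reductive and $\Pi$ is finite \'etale. Sending $\gamma$ to its transporter from $\gamma_0$ embeds the rational classes in this geometric class into $H^1(F,H)$.

Suppose that $\gamma$ contributes, and let $v\notin\Sigma$. Then $\phi_{\sigma_v}=1_{K_v^0}$, and $J_M(\gamma,\phi_{\sigma_v})$ is the orbital integral of the characteristic function of $M(\OF)$. So $\gamma$ is $M(F_v)$-conjugate to some $\gamma_v\in M(\OF)$. The reductions of $\gamma_v$ and $\gamma_0$ are semisimple and have the same image in the Chevalley quotient, so they are geometrically conjugate. The transporter is smooth because $p\nmid e$, and it is therefore an $H$-torsor over $\OF$. In particular the centralizer $H_v$ of $\gamma_v$ is a form of $H$ over $\OF$, and $M_\gamma$ is unramified at $v$. Lang's theorem and Hensel's lemma give the following.
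\begin{enumerate}
 \item The map $H_v(\OF)\to\Pi(F_v)$ is surjective.
 \item An $H_v$-torsor over $\OF$ is trivial if the induced $\Pi$-torsor has an $F_v$-point.
\end{enumerate}
It follows that $m^{-1}\gamma_vm\in M(\OF)$ if and only if $m\in H_v^0(F_v)M(\OF)$. The orbital integral thus equals $\vol(H_v^0(\OF))^{-1}$, which is $1+O(q_v^{-2})$ by our choice of measure.

The image of $\gamma$ in $H^1(F,\Pi)$ is unramified outside $\Sigma$. By class field theory it takes $\ll C^{|\Sigma|}$ values. Fix a contributing $\gamma_1$. The contributing classes with the same image come from elements of $H^1(F,M_{\gamma_1})$, and by 1 and 2 these elements are trivial at all finite $v\notin\Sigma$. The algebraic fundamental group of $M_{\gamma_1}$ has bounded rank and torsion, and the Galois group acts on it through a quotient of bounded order. By Kottwitz's description of Galois cohomology \cite[Sects.~1, 2]{Kot86}, the sets $H^1(F_v,M_{\gamma_1})$ and the fibers of the localization map on $H^1(F,M_{\gamma_1})$ therefore have bounded size. This leaves $\ll C^{|\Sigma|}$ possibilities.
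\end{proof}

\begin{lemma}\label{l:chi}
If $(M,\gamma)$ contributes, then $|\chi(M_\gamma)|\ll_\epsilon N^\epsilon$ for every $\epsilon>0$.
\end{lemma}
\begin{proof}
Let $L^*$ be the leading coefficient of $L(s,X^*(M_\gamma))$ at $s=1$. Take the self-dual measure at infinity. By the product formula for the discriminant of $B$ on $\mathfrak m_\gamma$, our measure on $M_\gamma(\A)$ is $L^*$ times the Tamagawa measure. The Tamagawa number of $M_\gamma$ is bounded, by Kottwitz's formula \cite{Kot88}. The archimedean volumes take finitely many values. Hence $|\chi(M_\gamma)|\ll L^*$.

The splitting field of $X^*(M_\gamma)$ has bounded degree and is unramified outside $\Sigma$, so its discriminant is $\ll N^C$. By Artin induction, a bounded power of $L^*$ is a product of bounded integral powers of residues of Dedekind zeta functions of its subfields. The Brauer--Siegel theorem gives $L^*\ll_\epsilon N^\epsilon$.
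\end{proof}

\subsection{The asymptotic formula}

\begin{theorem}\label{t:asymp}
There is a $\delta>0$ such that every compatible global datum satisfies
\[
 \mathcal L(\xi,K,\sigma)=|\mu|\,\chi(G)\,D+O(DN^{-\delta}).
\]
After decreasing $\delta$, the error term is also $O(D^{1-\delta})$.
\end{theorem}
\begin{proof}
The terms of \eqref{e:arthur} with $M=G$ and $\gamma$ central add up to
\[
 \chi(G)\sum_{z\in\mu}\tr\,\xi(z)\,h(z)=|\mu|\,\chi(G)\,D.
\]
All other contributing pairs are non-central, and satisfy $\gamma^e=1$ by Lemma~\ref{l:torsion}. For such a pair, Proposition~\ref{p:local} and Lemma~\ref{l:count} give
\[
 |h_M(\gamma)|\leq\frac{\dim\sigma}{\vol(K)}\prod_vJ_M(\gamma,\phi_{\sigma_v})\ll\frac{\dim\sigma}{\vol(K)}\,C^{|\Sigma|}\prod_{v\in\Sigma}q_v^{-\delta n_v}.
\]
We may assume $\delta\leq1$. By Proposition~\ref{p:arch} and Lemmas~\ref{l:count} and~\ref{l:chi}, the sum of all non-central terms is $\ll_\epsilon C^{|\Sigma|}DN^{\epsilon-\delta}$. Since $N\geq\prod_{v\in\Sigma}q_v$, we have $C^{|\Sigma|}\ll_\epsilon N^\epsilon$. This proves the first assertion. The second follows from \eqref{e:DN}.
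\end{proof}

Because Lemma~\ref{l:chi} uses the Brauer--Siegel theorem, we do not claim that the implied constant is effective.

\subsection{Existence of representations with prescribed inertial classes}
We say that a local datum $(K,\sigma)$ \emph{selects} the inertial class $\s_v$ if every irreducible representation of $G(F_v)$ containing $\sigma$ lies in $\s_v$. Some irreducible representation contains $\sigma$, since the compact induction of $\sigma$ is finitely generated. So the datum determines $\s_v$, and $Z_v^0$ acts on $\sigma$ by $\omega_{\s_v}$.

\begin{lemma}\label{l:select}
\begin{enumerate}
 \item Every inertial class that has a type is selected by a local datum.
 \item For fixed $v$ and $n$, the classes selected by local data of level at most $n$ lie in finitely many twist classes. Data of level $0$ select twists of the principal class.
\end{enumerate}
\end{lemma}
\begin{proof}
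The group $G(F_v)/G_v^+$ is abelian, so every smooth character of $K/(K\cap G_v^+)$ extends to it. If $\nu$ is a character of $G(F_v)/G_v^+$ and $v\notin S_0$, then $(K_v^0,\nu|_{K_v^0})$ selects the twist of the principal class by $\nu$. This proves the statement about level 0.

Let $(J,\rho)$ be a type for $\s_v$. After conjugation, $J$ lies in some $K\in\mathcal K_v$. Let $\sigma$ be an irreducible constituent of ${\rm Ind}_J^K\rho$. Any representation containing $\sigma$ contains $\rho$, so part 1 follows if $(K,\sigma)$ satisfies \eqref{e:norm}. If it does not, then $\sigma$ extends to a character $\nu$ of $G(F_v)/G_v^+$. In that case $\nu\in\s_v$, and we use $(K_v^0,\nu|_{K_v^0})$ instead.

For part 2, note that the constituents of $\sigma|_{K\cap G_v^+}$ are representations of the finite group $(K\cap G_v^+)/K(n)$, where we may assume $n\geq1$. By Clifford theory, two irreducible representations of $K$ with a common constituent on $K\cap G_v^+$ differ by a character of the abelian quotient. This character extends to $G(F_v)/G_v^+$.
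\end{proof}

\begin{theorem}\label{t:exist}
Consider the compatible pairs $(\xi,\s)$, in the sense of Sect.~\ref{s:introexist}, such that every $\s_v$ has a type. For all such pairs outside finitely many twist classes, there is a discrete automorphic representation $\pi$ with the following properties.
\begin{itemize}
 \item $\pi$ has weight $\xi$.
 \item $\pi_v\in\s_v$ for every finite place $v$.
 \item $\pi_v$ is $K_v^0$-spherical if $v\notin S_0$ and $\s_v$ is principal.
\end{itemize}
It is cuspidal if $\xi$ has regular highest weight, or if some $\s_v$ is supercuspidal, or if $G/Z$ is anisotropic over $F$.
\end{theorem}
\begin{proof}
Choose a local datum selecting each $\s_v$, taking $(K_v^0,\mathbf 1)$ when $v\notin S_0$ and $\s_v$ is principal. This gives a compatible global datum. By Theorem~\ref{t:asymp}, there is a constant $N_0$ such that $\mathcal L(\xi,K,\sigma)\neq0$ whenever $N>N_0$. In that case some discrete $\pi$ of weight $\xi$ contains $\sigma$, and it has the three required properties.

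Suppose that $N\leq N_0$. Then $|\xi|\leq N_0$, which leaves finitely many $\xi$ up to algebraic characters. Moreover the $n_v$ are bounded, and $n_v=0$ if $q_v>N_0$. By Lemma~\ref{l:select}, the pair $(\xi,\s)$ lies in one of finitely many twist classes.

If $\xi$ has regular highest weight, then $\pi_\infty$ is in the discrete series \cite{VZ84}, and $\pi$ is cuspidal by Wallach's theorem \cite{Wal84}. If $\pi_v$ is supercuspidal, all proper constant terms vanish because they factor through Jacquet modules of $\pi_v$. If $G/Z$ is anisotropic, there are no proper parabolic subgroups.
\end{proof}

\subsection{An application to congruences}
In this subsection $G(F\otimes\R)$ is compact. Fix a place $v\mid p$ and an isomorphism $\C\simeq\overline\Q_p$. Let $K^v=\prod_{w\neq v}K_w$ be a compact open subgroup of $G(\A_f^v)$ such that some $K_w$ is torsion-free. For a ring $R$, let $\mathcal A(R)$ be the space of locally constant $R$-valued functions on $G(F)\bs G(\A_f)/K^v$. Let $\mathbb T$ be the commutative ring generated by the Hecke operators at the places $w\nmid p$ where $K_w$ is hyperspecial.

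\begin{theorem}\label{t:cong}
Let $0\neq f\in\mathcal A(\Fp)$ be an eigenvector for $\mathbb T$ on which $Z_v^0$ acts by a character $\bar\omega$. Consider the inertial classes $\s_v$ that have a type and for which $\omega_{\s_v}$ reduces to $\bar\omega$. For all such classes outside finitely many twist classes, there is an automorphic representation $\pi$ of trivial weight, with non-zero $K^v$-fixed vectors, such that $\pi_v\in\s_v$ and the eigenvalues of $\mathbb T$ on $\pi$ reduce to those on $f$.
\end{theorem}
\begin{proof}
Let $(K,\sigma)$ be a local datum of level $n$ selecting $\s_v$. By Lemma~\ref{l:select} and the finiteness of $\mathcal K_v$, it suffices to treat a fixed $K$ and all large $n$.

The $K$-span of $f$ contains an irreducible subrepresentation $V$ over $\Fp$. We claim that $V$ is a constituent of the reduction of $\sigma$ if $n$ is large. Let $\bar K$ be the quotient of $K$ by a fixed normal open pro-$p$ subgroup. All irreducible smooth $\Fp$-representations of $K$ factor through $\bar K$. For each $p$-regular $g\in\bar K$, fix a lift $\tilde g\in K$ of order prime to $p$. If $\Psi$ is the Brauer character of the projective cover of $V$ as a $\bar K$-module, then the multiplicity of $V$ in the reduction of $\sigma$ is
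\[
 \frac1{|\bar K|}\sum_{g\ p\text{-regular}}\tr\,\sigma(\tilde g)\,\overline{\Psi(g)}.
\]
Each term with $\tilde g$ central equals $\Psi(1)\dim\sigma$, by the assumption on $\omega_{\s_v}$. The remaining terms involve finitely many fixed non-central elements, and are $o(\dim\sigma)$ as $n\to\infty$ by Proposition~\ref{p:deep}. This proves the claim.

The group $K$ acts freely on $G(F)\bs G(\A_f)/K^v$, with a finite number $r$ of orbits. For a finite free $R$-module $L$ with a smooth action of $K$, we therefore have
\[
 \mathcal M(L):=\Hom_K(L,\mathcal A(R))\simeq\Hom_R(L,R)^r.
\]
So $\mathcal M$ commutes with change of coefficients, and is exact over a field. Let $L$ be a stable lattice in $\sigma$ over the integers of a finite extension of $\Q_p$. The inclusion of $V$ in $\mathcal A(\Fp)$ is an eigenvector in $\mathcal M(V)$ with the same eigenvalues as $f$. By the claim, $\mathcal M(V)$ is a $\mathbb T$-subquotient of $\mathcal M(L)\otimes\Fp$. The Deligne--Serre lemma \cite[Lemme~6.11]{DS74} lifts these eigenvalues to an eigenvector in $\Hom_K(\sigma,\mathcal A(\C))$. Finally, $\mathcal A(\C)$ is a direct sum of the spaces of $K^v$-fixed vectors in automorphic representations of trivial weight. One of them has the lifted eigenvalues and contains $\sigma$, and its component at $v$ lies in $\s_v$.
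\end{proof}

\end{document}
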